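\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\mc}{\mathcal}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\supp}{\operatorname{supp}}

\title{Flats in the Hamiltonian group of a monotone symplectic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The group of Hamiltonian diffeomorphisms of a closed symplectic manifold is conjectured to have infinite diameter in Hofer's metric. We prove this for every monotone manifold of dimension at least ten, and we show that the group then contains isometric copies of $(\R^N,\ell^\infty)$ for all $N$. The proof compares spectral invariants over different finite fields. Given finitely many primes, we construct pairwise disjoint compact sets, each of which is superheavy in one of these characteristics. The construction combines the smallness of ``L-shaped domains'' with a way of separating two transverse Lagrangian planes by means of Moore spaces.
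\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. A Hamiltonian $H:[0,1]\times M\to\R$ generates a flow $\varphi_H^t$, and the time-one maps of these flows form the group $\Ham(M)$. The \emph{Hofer norm}
\[
\|\varphi\|=\inf\left\{\int_0^1(\max H_t-\min H_t)\,dt\;\bigg|\;\varphi^1_H=\varphi\right\}
\]
defines a bi-invariant metric on this group \cite{Hofer,LM}. This paper concerns the following long-standing problem; see \cite[Ch.\ 14]{MS17}.

\begin{conjecture}[Hofer diameter conjecture]
\label{conj:diam}
If $n\ge1$, then $\Ham(M)$ has infinite diameter.
\end{conjecture}

The conjecture is known for $S^2$ \cite{Pol98}, for symplectically aspherical manifolds \cite{Schwarz}, and for $\C P^n$ \cite{EP03}. Ostrover \cite{Ostrover} used spectral invariants to show that the universal cover of $\Ham(M)$ always has infinite diameter. The difficulty in passing to $\Ham(M)$ is that a long path might be shortened by a noncontractible loop. McDuff \cite{McDuff} overcame this under various hypotheses on the quantum homology of $M$.

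A stronger way for $\Ham(M)$ to be large is to contain flats. By a \emph{flat} of dimension $N$ we mean a homomorphism $\Phi:\R^N\to\Ham(M)$ with $\|\Phi(t)\|=\max_i|t_i|$. Quasi-isometric versions of these, in every dimension, were found by Py \cite{Py} when $M$ contains a suitable $\pi_1$-injective Lagrangian. Usher \cite{Usher13} found them when $M$ has a nontrivial autonomous Hamiltonian flow whose contractible closed orbits are all constant. For $S^2$, where the question goes back to Kapovich and Polterovich, they were constructed in \cite{CHS,PS}.

We call $M$ \emph{monotone} if $[\omega]=\lambda c_1$ on $\pi_2(M)$ for some $\lambda\ge0$. Our main result is:

\begin{theorem}
\label{thm:flats}
(proved in \S\ref{sec:hofer})
Let $M$ be monotone, of dimension at least $10$. Then $\Ham(M)$ contains flats of every finite dimension. In particular, Conjecture~\ref{conj:diam} holds for $M$.
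\end{theorem}

The theorem applies, for example, to every Fano manifold of complex dimension at least five with a K\"ahler form in the anticanonical class. As far as we know, the first assertion is new even for $\C P^n$.

To detect the flats we vary the coefficients of Floer homology. For a field $\K$, let $c_\K(H)$ denote the spectral invariant of the fundamental class $[M]$ over $\K$.

\begin{theorem}
\label{thm:sets}
(proved in \S\ref{sec:global})
Let $M$ be as in Theorem~\ref{thm:flats}, and let $p_1,\ldots,p_N$ be distinct primes. Then there are pairwise disjoint compact sets $Z_1,\ldots,Z_N\subset M$ and a constant $C$ such that
\[
|c_{\F_{p_i}}(H)|\le C
\]
for every $H\in C^\infty(M)$ which vanishes near $Z_i$.
\end{theorem}

In the language of \cite{EP09}, the set $Z_i$ is superheavy over $\F_{p_i}$. Write $\zeta_\K(H)=\lim_{m\to\infty}c_\K(mH)/m$ for the associated partial quasi-state. If $H$ equals $1$ near $Z_j$ and $0$ near the other $Z_i$, then $\zeta_{\F_{p_i}}(H)=\delta_{ij}$. This gives:

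\begin{corollary}
For $M$ as in Theorem~\ref{thm:flats}, the functionals $\zeta_{\F_p}$ on $C^\infty(M)$, with $p$ ranging over all primes, are linearly independent.
\end{corollary}

The closest earlier result that we know of is due to Kawamoto--Shelukhin \cite{KS}, who showed that spectral invariants on complex projective spaces depend on the coefficients. Our construction is local, and it needs no special Lagrangian submanifold of $M$.

The starting point is an idea of Gutt--Hutchings--Ramos \cite{GHR}. They bound capacities from above by enclosing a domain in an \emph{L-shaped domain}
\[
\left\{z\in\C^n\;\big|\;\pi|z_j|^2\le a_j\text{ for some $j$}\right\},
\]
which is unbounded in every coordinate but has capacity only $a_1+\cdots+a_n$. The complement of a product of $n$ planar grids is a periodic version of this domain, and we will see that it is small for the same reason: each of the $n$ cylinders can be paid for separately. What is left over is an $n$-dimensional union of Lagrangian planes. Two translates of this union meet only in isolated transverse points. We then remove these points by modifying one translate in a way that is legitimate modulo $p$, and the other in a way that is legitimate modulo $q$.

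\begin{remark}
Several ingredients of the last step have precedents. Lagrangian disks built from Moore spaces were used by Abouzaid--Seidel \cite{AS} and Lazarev--Sylvan \cite{LS} to construct Weinstein domains whose invariants depend on the characteristic. Minimax values that depend on the field are discussed by Wei \cite{Wei}. Playing two primes against each other is the mechanism behind Pontryagin's surfaces \cite{Pontryagin} in dimension theory.
\end{remark}

\begin{remark}
We do not prove Conjecture~\ref{conj:diam} in general. The condition $n\ge5$ comes from embedding a Moore space in $S^{n-1}$. Monotonicity is used only in \S\ref{sec:spectral} and \S\ref{sec:hofer}; the geometric construction, Proposition~\ref{prop:global}, works on every closed symplectic manifold of dimension at least ten.
\end{remark}

\subsection*{Organization of the paper}

In \S\ref{sec:families} we introduce families of Hamiltonians and their stationary sets. In \S\ref{sec:spectral} we show that spectral invariants are bounded away from a stationary set. In \S\ref{sec:L} we treat periodic L-shaped domains, and in \S\ref{sec:planes} we separate two Lagrangian planes. These pieces are assembled in \S\ref{sec:global} to prove Theorem~\ref{thm:sets}. Theorem~\ref{thm:flats} is deduced in \S\ref{sec:hofer}.

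\section{Families of Hamiltonians}
\label{sec:families}

In Darboux coordinates $z=(x,y)$ we write $\omega=\sum dy_j\wedge dx_j$ and $X_H=(\partial_yH,-\partial_xH)$. We put $T^l=\R^l/\Z^l$. The concatenation $H*H'$ is the Hamiltonian which runs first $H$ and then $H'$, each in half the time, using a fixed reparametrization that is constant near the endpoints.

\begin{definition}
A $C^1$ function $e:\R^r\to\R$ is \emph{conical} if $e(sw)=s^2e(w)$ for $s>0$ and $\nabla e(w)\neq0$ for $w\ne0$. It is \emph{$\K$-linked} if there is a linear subspace $V$ such that $e>0$ on $V\setminus\{0\}$ and the map
\[
H_*(\R^r,\{e<0\};\K)\longrightarrow H_*(\R^r,\R^r\setminus V;\K)
\]
is nonzero.
\end{definition}

For example, a nondegenerate quadratic form is linked over every field. We allow $r=0$. Write $(e\oplus e')(w,w')=e(w)+e'(w')$.

\begin{lemma}
\label{lem:sum}
If $e$ and $e'$ are conical, then so is $e\oplus e'$, and the inclusion
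\[
(\R^{r+r'},\{e\oplus e'<0\})\longrightarrow(\R^r,\{e<0\})\times(\R^{r'},\{e'<0\})
\]
is an isomorphism on homology. If $e$ and $e'$ are $\K$-linked, then so is $e\oplus e'$.
\end{lemma}

\begin{proof}
The first claim is immediate. Cover $\{e\oplus e'<0\}$ by its open subsets $A$, where $e<0$, and $A'$, where $e'<0$. Scaling $w'$ to zero shows that $A\to\{e<0\}\times\R^{r'}$ is a homotopy equivalence, and likewise for $A'$. Also $A\cap A'=\{e<0\}\times\{e'<0\}$. Mayer--Vietoris now gives the second claim. The third follows from the K\"unneth formula, using the subspace $V\times V'$.
\end{proof}

\begin{lemma}
\label{lem:closed}
Let $e$ be $\K$-linked. After a linear change of coordinates on $\R^r$, there are a $C^1$ function $f_1:T^r\to\R$ and a nonzero homogeneous class $b\in H_*(T^r;\K)$ such that:
\begin{description}
\item{(i)} $f_1=e$ near $0$.
\item{(ii)} The only critical point of $f_1$ in $f_1^{-1}(0)$ is $0$.
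\item{(iii)} Some cycle representing $b$ lies in $\{f_1\le0\}$, and every such cycle meets $\{f_1\ge0\}$.
\end{description}
\end{lemma}

\begin{proof}
Choose coordinates with $V=\{0\}\times\R^{r-j}$, and let $\overline V\subset T^r$ be the corresponding subtorus. If $j=0$, let $\Gamma$ be the origin. Otherwise let $S$ be the sphere of radius $1/4$. By hypothesis there is a cycle in $S\cap\{e<0\}$ which is homologous in $S\setminus V$ to a nonzero multiple of $S\cap(\R^j\times\{0\})$. Join the cone on this cycle, the homology, and the same multiple of the part of $T^j\times\{0\}$ outside $S$. The result is a $\K$-cycle $\Gamma$ in $T^r$.

In both cases $\Gamma$ meets $\overline V$ only at $0$, with nonzero intersection number. Let $b=[\Gamma]$, so that every cycle representing $b$ meets $\overline V$. A partition of unity gives a function $f_1$ which equals $e$ near $0$, is negative on the rest of $\Gamma$, and is positive on the rest of $\overline V$. This ensures (i) and (iii).

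For (ii), fix a small closed ball $D$ about $0$ on which $f_1=e$. A $C^1$-small perturbation supported away from $0$ makes $f_1$ smooth outside $D$, and creates no critical points in $D$. Now add a small generic multiple of a function which is $0$ near the origin and $1$ outside $D$, and apply Sard's theorem. The sign conditions survive by compactness.
\end{proof}

\begin{definition}
A \emph{$\K$-family} on $M$ is a pair $\mc G=(G,e)$. Here $e$ is a $\K$-linked conical function on some $\R^r$, and $G(t,z,v)$ is a smooth Hamiltonian on $M$ depending on a parameter $v=(w,\tau)\in\R^r\times T^l$. We require $G$ and its first derivatives to be bounded. Let $g_v^t$ be the flow of $G(\cdot,\cdot,v)$. A pair $(z,v)$ is \emph{stationary} if
\begin{equation}
\label{eqn:stat}
\int_0^1(\partial_vG)(t,g_v^t(z),v)\,dt+(\nabla e(w),0)=0.
\end{equation}
For $S\subset M$ define
\[
\mc G^{-1}(S)=\left\{z\in M\;\big|\;\text{$(z,v)$ is stationary and $g^1_v(z)\in S$ for some $v$}\right\}.
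\]
The \emph{stationary set} of $\mc G$ is $Z(\mc G)=\mc G^{-1}(M)$.
\end{definition}

Since $|\nabla e(w)|\to\infty$ as $|w|\to\infty$, the stationary pairs form a compact set when $M$ is closed. By Lemma~\ref{lem:sum}, two $\K$-families can be concatenated to a $\K$-family $\mc G*\mc G'=(G*G',e\oplus e')$, whose parameter is $(v,v')$. Equation \eqref{eqn:stat} then splits into one equation for $v$ and one for $v'$, so
\begin{equation}
\label{eqn:comp}
(\mc G*\mc G')^{-1}(S)=\mc G^{-1}\big((\mc G')^{-1}(S)\big).
\end{equation}

The same definitions make sense on $\R^{2n}$, for Hamiltonians which are periodic or are supported in a fixed compact set. There we can \emph{rescale} a family by $\epsilon>0$, replacing $(G,e)$ by $(\epsilon^2G(t,z/\epsilon,v),\epsilon^2e)$. This dilates the trajectories and the stationary set by $\epsilon$.

\section{Spectral invariants}
\label{sec:spectral}

We begin by stating the facts from Floer theory that we need. Let $X$ be a closed connected monotone manifold and $\K$ a field. The action of a contractible $1$-periodic orbit $\gamma$ with capping disk $D$ is $\int_0^1H_t(\gamma(t))\,dt-\int_D\omega$. Each nonzero homogeneous class $a\in H_*(X;\K)$ has a spectral invariant $c(a;H)\in\R$, and $c_\K(H)=c([X];H)$. It is unchanged by reparametrizing time, it satisfies $c(a;0)=0$, and it has the following properties; see \cite{Schwarz,Oh,Usher08} and \cite[Ch.\ 12]{MS12}.

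\begin{description}
\item{(Continuity)} $\int_0^1\min(H_t-H'_t)\,dt\le c(a;H)-c(a;H')\le\int_0^1\max(H_t-H_t')\,dt$.
\item{(Spectrality)} If $H$ is nondegenerate, then $c(a;H)$ is the action of a capped contractible orbit. If $\lambda>0$, this orbit can be taken to have Conley--Zehnder index determined by $\deg a$ and $\dim X$. If $X$ is a torus, then $c(a;H)$ is the action of a contractible orbit for every $H$.
\item{(Minimax)} If $X$ is a torus and $u\in C^\infty(X)$ is $C^2$-small, then $c(a;u)$ is the infimum of $\max_\Gamma u$ over the cycles $\Gamma$ representing $a$.
\item{(Product)} If $X'$ is a torus, then $c(a\otimes a';H\oplus H')=c(a;H)+c(a';H')$ on $X\times X'$.
\end{description}

The product of a monotone manifold with a torus is monotone, so the last statement makes sense. It is \cite[Thm.\ 5.1]{EP09}. Its proof works over any field, since it uses only the K\"unneth isomorphism of Floer complexes and the existence of orthogonal bases for filtered complexes, for which see also \cite{UZ}.

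\begin{lemma}
\label{lem:speed}
Let $K_s$, $s\in[0,1]$, be a smooth path of Hamiltonians on $X$. Suppose that $\int_0^1(\partial_sK_s)(t,\gamma(t))\,dt\le0$ for every $s$ and every contractible $1$-periodic orbit $\gamma$ of $K_s$. Then $c(a;K_1)\le c(a;K_0)$.
\end{lemma}

\begin{proof}
By compactness there is a finite-dimensional space of Hamiltonians $P$ such that $(z,s,P)\mapsto(z,\varphi^1_{K_s+P}(z))$ is transverse to the diagonal for small $P$. By Sard and Fubini, there are arbitrarily small $P$ for which $K_s+P$ is nondegenerate on an open set of $s$ of full measure. Given $\delta>0$, compactness of the set of orbits shows that the integral in the statement is at most $\delta$ on all contractible orbits of $K_s+P$, once $P$ is small enough.

On an interval of nondegenerate parameters, the actions of the capped orbits are countably many smooth functions of $s$. The derivative of each is the above integral, hence is at most $\delta$. By Spectrality, the Lipschitz function $s\mapsto c(a;K_s+P)$ agrees at each point with one of them, so its derivative is at most $\delta$ almost everywhere. Integrate, and let $P$ and $\delta$ tend to zero.
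\end{proof}

The next proposition is a parametrized form of the displacement argument in \cite{Ostrover}. We turn the parameters into coordinates on a torus, and then use a steep function to keep the spectral invariant away from the unwanted critical points on that torus.

\begin{proposition}
\label{prop:bound}
Let $\mc G=(G,e)$ be a $\K$-family on a closed connected monotone manifold $M$. If $H\in C^\infty(M)$ vanishes near $Z(\mc G)$, then $|c_\K(H)|\le2\sup|G|$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We first make the parameter space compact. Take $f_1$ and $b$ from Lemma~\ref{lem:closed}. Let $B=1+\sup|\partial_vG|$. Choose $R$ such that $|\nabla e(w)|>B+1$ for $|w|\ge R$, and choose $A>1+\max_{|w|\le R}|e|$. Let $\beta:\R^r\to[0,1]$ be a cutoff function supported in $(-1/2,1/2)^r$ and equal to $1$ near $0$. For $L>0$ define
\[
Y=(\R^r/L\Z^r)\times T^l,\qquad f(w)=L^2f_1(w/L),\qquad \widehat G=\beta(w/L)\,G.
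\]
Fix $L$ large. Then $f=e$ and $\widehat G=G$ for $|w|\le R+1$, and $|\partial_v\widehat G|\le B$ everywhere. Moreover
\begin{equation}
\label{eqn:isolate}
|f(w)|\le2A+1\ \text{ and }\ |\nabla f(w)|\le B+1\quad\Longrightarrow\quad|w|<R.
\end{equation}
Indeed, by Lemma~\ref{lem:closed}(ii), these inequalities force $w/L$ into the region where $f_1=e$.

Let $u(w)$ be a smooth function within $\delta<1$ of $f$ in $C^1$. Since $\supp H$ misses $Z(\mc G)$, for $\delta$ small we have:
\begin{description}
\item{(*)} Equation \eqref{eqn:stat}, with $u$ in place of $e$, has no solution with $z\in\supp H$ and $|w|\le R$.
\end{description}
Choose a smooth nondecreasing function $\rho$ which is $0$ on $(-\infty,A]$ and $1$ on $[2A,\infty)$. Put $\Lambda=\max|H|$ and
\[
u_s=u+\Lambda(1-s)\rho(u)-\Lambda s\rho(-u),\qquad s\in[0,1].
\]
Then $\nabla u_s$ is a multiple of $\nabla u$ by a factor at least $1$. Also $u_s\le\delta$ on $\{f\le0\}$, and $u_s\ge-\delta$ on $\{f\ge0\}$.

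\emph{Step 2.} Let $X'=Y\times T^{r+l}$ be the symplectic torus in which the second factor carries the variables conjugate to $v$. Regard $b$ as a class in $X'$ by taking its product with a point. We claim that
\begin{equation}
\label{eqn:minimax}
|c(b;u_s)|\le\delta.
\end{equation}
For $\kappa>0$, the contractible orbits of $\kappa u_s$ are constant. Thus $c(b;\kappa u_s)/\kappa$ is a critical value of $u_s$ which depends continuously on $\kappa$, and by Sard's theorem it is constant. For small $\kappa$, the Minimax property and Lemma~\ref{lem:closed}(iii) place it in $[-\delta,\delta]$. This proves \eqref{eqn:minimax}.

Now consider the Hamiltonians
\[
K_s=(sH)*\widehat G+u_s
\]
on $M\times X'$, and the class $a=[M]\otimes b$. By Continuity, Product and \eqref{eqn:minimax},
\begin{equation}
\label{eqn:compare}
|c(a;K_s)-c_\K(sH)|\le\sup|G|+\delta.
\end{equation}

\emph{Step 3.} We check the hypothesis of Lemma~\ref{lem:speed}. Along an orbit of $K_s$ the parameter $v$ is constant. Let $z\in M$ be the position of the orbit at the end of the $sH$ stage. If the orbit is contractible, then the total change in the conjugate variables is zero. This is equation \eqref{eqn:stat} for $(z,v)$, with $\widehat G$ and $u_s$ in place of $G$ and $e$. In particular $|\nabla u(w)|\le|\nabla u_s(w)|\le B$. The integral of $\partial_sK_s$ along the orbit is
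\begin{equation}
\label{eqn:rate}
H(z)-\Lambda\big(\rho(u(w))+\rho(-u(w))\big).
\end{equation}
If $|u(w)|\ge2A$, this equals $H(z)-\Lambda\le0$. Otherwise \eqref{eqn:isolate} gives $|w|<R$. Then $|u(w)|<A$, so $u_s=u$ and $\widehat G=G$ near $w$. By (*) we have $z\notin\supp H$, and \eqref{eqn:rate} vanishes.

Therefore $c(a;K_1)\le c(a;K_0)$, and \eqref{eqn:compare} yields $c_\K(H)\le2\sup|G|+2\delta$. Repeating the argument with $(1-s)H$ in place of $sH$ yields $c_\K(H)\ge-2\sup|G|-2\delta$. Finally let $\delta\to0$.
\end{proof}

\section{Periodic L-shaped domains}
\label{sec:L}

Let $\Gamma\subset T^2$ be the grid $\{x=1/2\}\cup\{y=1/2\}$, and let
\[
\Delta=\Gamma\times\cdots\times\Gamma\subset T^{2n}.
\]
A point lies outside $\Delta$ exactly when $z_j$ lies in the open unit square for some $j$. Thus $T^{2n}\setminus\Delta$ is a union of $n$ cylinders. In analogy with the additive formula of \cite[Lem.\ 3.1]{GHR}, we dispose of it with a sum of $n$ Hamiltonians, one for each cylinder.

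\begin{lemma}
\label{lem:L}
For every neighborhood $U$ of $\Delta$, there is a family $\mc L$ on $T^{2n}$ with $r=0$ and $Z(\mc L)\subset U$.
\end{lemma}

Since $r=0$, this is a $\K$-family for every $\K$. The lemma is close to Ishikawa's superheaviness of $\Gamma$ \cite{Ishikawa}, and the use of a loop follows Polterovich's stable displacement argument \cite{Pol95}.

\begin{proof}
Suppose first that $n=1$. Choose a closed square $D\subset(-1/2,1/2)^2$ whose complement in $T^2$ lies in $U$. Let $\chi$ be supported in $(-1/2,1/2)^2$ and equal to $1$ near $D$. For $\tau\in T^1$ let $\gamma(\tau)=2(\cos2\pi\tau,\sin2\pi\tau)$. Writing $\wedge$ for the determinant, define
\[
G(t,z,\tau)=\sum_{m\in\Z^2}\chi(\zeta_m)\;\gamma(\tau)\wedge\zeta_m,\qquad\zeta_m=z-m-t\gamma(\tau).
\]
The trajectory of a point $z\in D$ is $z+t\gamma(\tau)$. Along it we have $\zeta_0=z$ and $\partial_\tau G=\gamma'\wedge z-t\,\gamma\wedge\gamma'$. The left side of \eqref{eqn:stat} is therefore
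\[
\gamma'\wedge z-\tfrac12\gamma\wedge\gamma'\le\frac{4\pi}{\sqrt2}-4\pi<0.
\]
So no point of $D$ belongs to a stationary pair.

For general $n$, use the Hamiltonian $\sum_jG(t,z_j,\tau_j)$ with $\tau\in T^n$. If $z_j\in D$ for some $j$, then the $j^{th}$ component of \eqref{eqn:stat} fails. For $D$ large enough, this excludes every point outside $U$.
\end{proof}

\section{Separating two Lagrangian planes}
\label{sec:planes}

From now on $n\ge5$. The aim of this section is the following local model.

\begin{proposition}
\label{prop:planes}
Let $p\ne q$ be primes. There are an $\F_q$-family $\mc A$ and an $\F_p$-family $\mc B$ on $\R^{2n}$, with Hamiltonians supported in a fixed compact set, such that
\[
\mc A^{-1}(\{x=0\})\cap\mc B^{-1}(\{y=0\})=\emptyset.
\]
\end{proposition}

We need two topological lemmas.

\begin{lemma}
\label{lem:moore}
For each prime $p$ there is an $\F_p$-linked conical function $e_p$ on $\R^n$ such that $H_*(\R^n,\{e_p<0\};\Z)$ and $H_*(\R^n,\{e_p>0\};\Z)$ are finite $p$-groups.
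\end{lemma}

\begin{proof}
Map the closed unit disk to $\C^2\subset\R^{n-1}\subset S^{n-1}$ by
\[
\zeta\longmapsto\big(\zeta^p,(1-|\zeta|^2)\zeta\big).
\]
This map identifies only boundary points with equal $p^{th}$ powers. Its image $P$ is thus a Moore space, with reduced homology $\Z/p$ in degree one. Near the origin $P$ is a smooth surface. A small round sphere $S^{n-4}$ in the normal space there has linking number $\pm1$ with the fundamental $\F_p$-cycle of $P$.

As $P$ is semialgebraic, it has a compact smooth regular neighborhood $U$ which misses this sphere. After a M\"obius transformation, the sphere is $V\cap S^{n-1}$ for a linear subspace $V$ of codimension three. Choose a smooth function $h$ on $S^{n-1}$ with $0$ as a regular value and $\{h\le0\}=U$, and let $e_p(w)=|w|^2h(w/|w|)$.

This function is conical, and the linking number shows that it is $\F_p$-linked. The sets $\{e_p<0\}$ and $\{e_p>0\}$ are homotopy equivalent to $P$ and $S^{n-1}\setminus P$. The homological claims follow, the second by Alexander duality.
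\end{proof}

For $\xi=(\xi',\eta_+,\eta_-)\in\R^n\times\R^3\times\R^3$, put
\[
\widetilde e_p(\xi)=e_p(\xi')+|\eta_+|^2-|\eta_-|^2.
\]
By Lemma~\ref{lem:sum} this is again $\F_p$-linked.

\begin{lemma}
\label{lem:cancel}
If $p\ne q$, then there is a compactly supported smooth function $\sigma(x,\xi)$ on $\R^n\times\R^{n+6}$ such that $\widetilde e_p(\xi)-e_q(x)+\sigma(x,\xi)$ has no critical points.
\end{lemma}

\begin{proof}
Let $E(x,\xi)=\widetilde e_p(\xi)-e_q(x)$, a conical function on $\R^m$ with $m=2n+6$. The tensor and torsion products of a finite $p$-group with a finite $q$-group vanish. So Lemmas~\ref{lem:sum} and \ref{lem:moore} give $H_*(\R^m,\{E<0\};\Z)=0$. Hence $N=\{E\le0\}\cap S^{m-1}$ is acyclic.

Next we show that $\partial N$ is simply connected. It is homotopy equivalent to the $C^1$ hypersurface $\Sigma=\{E=0\}\setminus\{0\}$. The loci $\eta_+=0$ and $\eta_-=0$ are submanifolds of $\Sigma$ of codimension three. On their complement, the map
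\[
(x,\xi)\longmapsto\left(x,\ \xi',\ \frac{\eta_+}{|\eta_+|},\ \frac{\eta_-}{|\eta_-|},\ |\eta_+||\eta_-|\right)
\]
is a homeomorphism onto $\R^{2n}\times S^2\times S^2\times(0,\infty)$. Thus $\partial N$ is connected and simply connected. By van Kampen's theorem for $S^{m-1}$, so is $N$. Therefore $N$ is contractible.

Replace $E|_{S^{m-1}}$ by a $C^1$-close smooth function, which changes $N$ by an isotopy. A compact contractible smooth manifold of dimension at least six with simply connected boundary is a disk \cite[\S9]{Milnor}. Any smooth codimension zero disk in a sphere is ambient isotopic to a hemisphere \cite{Palais}. We thus obtain a $C^1$ family of functions $h_s$ on $S^{m-1}$, each having $0$ as a regular value, from a linear coordinate $h_0=w_1$ to $h_1=E|_{S^{m-1}}$. (To finish the family, interpolate linearly between two functions which both cut out the hemisphere.)

By compactness, $|h_s|+|\nabla h_s|$ has a positive lower bound. Let $s:\R\to[0,1]$ be a smooth function which is $0$ near $-\infty$ and $1$ near $+\infty$. If its derivative is small enough, then
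\[
F(w)=|w|^2\,h_{s(\log|w|)}(w/|w|)
\]
has no critical points in $\R^m\setminus\{0\}$. It equals $E$ outside a compact set, and $|w|w_1$ near $0$. Near $0$, replace the factor $|w|$ by a positive nondecreasing smooth function of $|w|$ which is constant near $0$. There $\partial F/\partial w_1>0$, so now $F$ has no critical points at all. Take $\sigma$ to be a smooth $C^1$-approximation of the compactly supported function $F-E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:planes}.]
Let $R_0=\max|\partial_x\sigma|$, and let $\chi(y)$ be a compactly supported function equal to $1$ near $\{|y|\le R_0\}$. Define
\[
\mc B=\big(\chi(y)\sigma(x,\xi),\ \widetilde e_p\big).
\]
The trajectory which ends at $(x,0)$ is $t\mapsto(x,(1-t)\partial_x\sigma)$. Consequently
\begin{equation}
\label{eqn:B}
\mc B^{-1}(\{y=0\})=\left\{\big(x,\partial_x\sigma(x,\xi)\big)\;\big|\;\partial_\xi\sigma(x,\xi)+\nabla\widetilde e_p(\xi)=0\right\}.
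\end{equation}
This set lies in $\{|y|\le R_0\}$.

Choose $R_1$ such that $|\nabla e_q(w)|>R_0$ for $|w|\ge R_1$. Let $\pi:\R^n\to\R^n$ be a bounded smooth map with $|D\pi|\le1$ and $\pi(w)=w$ for $|w|\le R_1$. Let $R_2$ be the supremum of $|\partial_y(\chi(y)\langle\pi(w),y\rangle)|$. Let $\chi_1(x)\in[0,1]$ be compactly supported and equal to $1$ for $|x|\le R_2+1$. Define
\[
\mc A=\big(-\chi_1(x)\chi(y)\langle\pi(w),y\rangle,\ e_q\big).
\]

Suppose that $(x,y)\in\mc A^{-1}(\{x=0\})$, with parameter $w$, and that $|y|\le R_0$. Since $|\dot x|\le R_2$, the whole trajectory lies in the region where $\chi_1=1$. Hence $y$ is constant along it, and $x=\pi(w)$. Equation \eqref{eqn:stat} reads
\[
\nabla e_q(w)=D\pi(w)^Ty.
\]
It forces $|w|<R_1$, so that $x=w$ and $y=\nabla e_q(x)$. If this point also belonged to \eqref{eqn:B}, then $(x,\xi)$ would be a critical point of $\widetilde e_p(\xi)-e_q(x)+\sigma(x,\xi)$. This contradicts Lemma~\ref{lem:cancel}.
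\end{proof}

\section{Disjoint stationary sets}
\label{sec:global}

We first combine the last two sections on the torus.

\begin{lemma}
\label{lem:torus}
For primes $p\ne q$, there are an $\F_q$-family $\mc Q$ and an $\F_p$-family $\mc P$ on $T^{2n}$ with $Z(\mc Q)\cap Z(\mc P)=\emptyset$.
\end{lemma}

\begin{proof}
Let $\Delta'$ be the translate of $\Delta$ by $(1/2,\ldots,1/2)$. The two planar grids cross transversely at two points, so $\Delta\cap\Delta'$ consists of $2^n$ points. Surround these points by small disjoint balls. In each ball there are linear symplectic coordinates in which $\Delta=\{x=0\}$ and $\Delta'=\{y=0\}$.

Rescale the families of Proposition~\ref{prop:planes} until their Hamiltonians are supported in such a ball, and place one copy of each in every ball. Let $\overline{\mc A}$ be the concatenation of the copies of $\mc A$, and define $\overline{\mc B}$ likewise. Their flows preserve each ball and fix every point outside the balls. The compact sets $\overline{\mc A}^{-1}(\Delta)$ and $\overline{\mc B}^{-1}(\Delta')$ are therefore disjoint: inside the balls by Proposition~\ref{prop:planes}, and outside because $\Delta$ and $\Delta'$ do not meet there.

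The stationary pairs form compact sets. So $\overline{\mc A}^{-1}(U)$ and $\overline{\mc B}^{-1}(U')$ are still disjoint for small neighborhoods $U\supset\Delta$ and $U'\supset\Delta'$. Lemma~\ref{lem:L} provides families $\mc L$ and $\mc L'$ with $Z(\mc L)\subset U$ and $Z(\mc L')\subset U'$. By \eqref{eqn:comp} we can take $\mc Q=\overline{\mc A}*\mc L$ and $\mc P=\overline{\mc B}*\mc L'$.
\end{proof}

\begin{proposition}
\label{prop:global}
Let $M$ be any closed symplectic manifold of dimension at least $10$, and let $p_1,\ldots,p_N$ be distinct primes. Then there are $\F_{p_i}$-families $\mc G_i$ on $M$ whose stationary sets are pairwise disjoint.
\end{proposition}

\begin{proof}
Cover $M$ by finitely many compact sets $K_\alpha$, each contained in a Darboux chart. Say that a triple $(i,j,\alpha)$ with $i<j$ is \emph{separated} if
\[
Z(\mc G_i)\cap Z(\mc G_j)\cap K_\alpha=\emptyset.
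\]
Start with trivial families, for which $G=0$ and $r=l=0$. It suffices to show that we can separate any one triple while keeping those already separated.

Fix $(i,j,\alpha)$, and apply Lemma~\ref{lem:torus} with $p=p_i$ and $q=p_j$. Lift $\mc P$ and $\mc Q$ to $\R^{2n}$ and rescale them by $\epsilon$. Multiply their Hamiltonians by a fixed cutoff function which is supported in the chart and equals $1$ near $K_\alpha$. This gives families $\mc P_\epsilon$ and $\mc Q_\epsilon$ on $M$. Their Hamiltonian vector fields are $O(\epsilon)$, uniformly in the parameters. For small $\epsilon$, trajectories starting in $K_\alpha$ thus stay where the cutoff is $1$, and so
\[
Z(\mc P_\epsilon)\cap Z(\mc Q_\epsilon)\cap K_\alpha=\emptyset.
\]

Replace $\mc G_i$ by $\mc P_\epsilon*\mc G_i$, and $\mc G_j$ by $\mc Q_\epsilon*\mc G_j$. By \eqref{eqn:comp}, the new stationary sets lie in $Z(\mc P_\epsilon)$ and $Z(\mc Q_\epsilon)$ respectively, so $(i,j,\alpha)$ is now separated. They also lie within distance $O(\epsilon)$ of the old stationary sets. By compactness, the previously separated triples remain separated when $\epsilon$ is small.
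\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sets}.]
Take $Z_i=Z(\mc G_i)$ from Proposition~\ref{prop:global}, and apply Proposition~\ref{prop:bound} to each $\mc G_i$.
\end{proof}

\section{Hofer's metric}
\label{sec:hofer}

It remains to deal with loops. A loop can shift spectral invariants by a large amount, but on a monotone manifold it shifts them by nearly the same amount over every field. This is the usual relation between the action and the Maslov index of a loop, as used for example in \cite{EP03,McDuff}.

\begin{lemma}
\label{lem:loops}
Suppose that $[\omega]=\lambda c_1$ on $\pi_2(M)$ with $\lambda\ge0$. For any fields $\K,\K'$ and any Hamiltonian $H$,
\[
|c_\K(H)-c_{\K'}(H)|\le\|\varphi^1_H\|+\lambda n.
\]
\end{lemma}

\begin{proof}
First let $L$ be a Hamiltonian with $\varphi^1_L=\mathrm{id}$. Let $h$ be a $C^2$-small Morse function. Then $L*h$ is nondegenerate, and its $1$-periodic orbits are the loops $\varphi^t_L(z)$, $z\in\operatorname{Crit}(h)$, each followed by a constant path. Spectrality shows that one of these is contractible, and so the loops $\varphi^t_L(z)$ are contractible for all $z\in M$.

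Transport a capping of one such loop along paths in $M$. Neither its action for $L$ nor the Maslov index of the linearized flow changes. So there are constants $a_0$ and $\mu_0$ such that each capped orbit of $L*h$ has action and index
\[
a_0+h(z)-\omega(S),\qquad\mu_0+\operatorname{ind}_h(z)-2c_1(S),
\]
for some $z\in\operatorname{Crit}(h)$ and $S\in\pi_2(M)$. Here the index is normalized to increase with the Morse index.

If two capped orbits have equal index, then $|c_1(S)-c_1(S')|\le n$. Their actions then differ by at most $\lambda n+\max h-\min h$. When $\lambda=0$ this bound holds for any two capped orbits. Applying Spectrality over both fields and letting $h\to0$, we get
\begin{equation}
\label{eqn:loop}
|c_\K(L)-c_{\K'}(L)|\le\lambda n.
\end{equation}

Now let $F$ be any Hamiltonian with $\varphi^1_F=\varphi^1_H$, and put $\overline F_t=-F_{1-t}$. Then $L=H*\overline F$ generates a loop. By Continuity, over each field the difference $c(H)-c(L)$ lies between $\int_0^1\min F_t\,dt$ and $\int_0^1\max F_t\,dt$. Combine this with \eqref{eqn:loop} and take the infimum over $F$.
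\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flats}.]
Apply Theorem~\ref{thm:sets} to $2N$ distinct primes. Choose smooth functions $H_1,\ldots,H_{2N}:M\to[0,1]$ with disjoint supports such that $H_i=1$ near $Z_i$. For $t\in\R^N$ define
\[
F_t=\frac12\sum_{i=1}^Nt_i\,(H_{2i-1}-H_{2i}),\qquad\Phi(t)=\varphi^1_{F_t}.
\]
Since the supports are disjoint, $\Phi$ is a homomorphism, and
\[
\|\Phi(t)\|\le\max F_t-\min F_t=\max_i|t_i|.
\]

For the reverse inequality, note that $F_t$ equals $t_i/2$ near $Z_{2i-1}$ and $-t_i/2$ near $Z_{2i}$. Adding a constant to a Hamiltonian adds the same constant to its spectral invariants. So Theorem~\ref{thm:sets} gives
\[
\left|c_{\F_{p_{2i-1}}}(F_t)-\frac{t_i}2\right|\le C,\qquad\left|c_{\F_{p_{2i}}}(F_t)+\frac{t_i}2\right|\le C.
\]
By Lemma~\ref{lem:loops}, $\|\Phi(t)\|\ge|t_i|-2C-\lambda n$ for all $t$ and $i$. Applying this to $mt$, for $m$ a positive integer, we find that
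\[
m\|\Phi(t)\|\ge\|\Phi(mt)\|\ge m|t_i|-2C-\lambda n.
\]
Dividing by $m$ and letting $m\to\infty$ shows that $\|\Phi(t)\|=\max_i|t_i|$.
\end{proof}

\end{document}
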